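\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\def\sH{{\mathfrak H}} \def\sK{{\mathfrak K}} \def\sL{{\mathfrak L}}
\def\sM{{\mathfrak M}} \def\sJ{{\mathfrak J}} \def\sP{{\mathfrak P}}
\def\dC{{\mathbb C}} \def\dD{{\mathbb D}} \def\dR{{\mathbb R}}
\def\dT{{\mathbb T}} \def\dZ{{\mathbb Z}}
\def\cB{{\mathcal B}} \def\cD{{\mathcal D}} \def\cF{{\mathcal F}}
\def\cG{{\mathcal G}} \def\cH{{\mathcal H}} \def\cM{{\mathcal M}}
\def\cO{{\mathcal O}} \def\cP{{\mathcal P}} \def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}} \def\cS{{\mathcal S}} \def\cW{{\mathcal W}}
\def\bB{{\mathbf B}} \def\bS{{\mathbf S}} \def\bT{{\mathbf T}}
\def\bw{{\mathbf w}}
\def\wt{\widetilde} \def\wh{\widehat} \def\f{\varphi} \def\eps{\varepsilon}
\def\RE{{\rm Re\,}} \def\IM{{\rm Im\,}} \def\reg{{\rm reg\,}}
\def\tr{{\rm tr\,}} \def\cspan{{\rm \overline{span}\,}}
\def\uphar{{\upharpoonright\,}}

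\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stieltjes families of several variables]
{Stieltjes and inverse Stieltjes families of several variables and their representations by nonnegative relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arlinski\u{\i} and Hassi represented all Stieltjes and inverse Stieltjes families of linear relations by compressed resolvents of nonnegative selfadjoint relations and their transforms. We show that such representations exist for all families of $d$ variables if and only if $d\le 2$. The positive part follows from a realization of an arbitrary Nevanlinna family of two variables which has no real singularities other than those dictated by the family. For $d\ge3$ the representation fails even for a scalar rational function with a finite-dimensional selfadjoint realization, and the representable families are characterized by matrix monotonicity. As consequences, the Bessmertny\u{\i} class is shown to contain all homogeneous positive functions of three variables, and McCarthy's Champagne conjecture is proved in two variables and disproved in three or more.
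\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with holomorphic families of linear relations in a Hilbert space $\sM$ which depend on $d$ complex variables, are dissipative when all variables lie in the upper half-plane, and have a fixed sign when all variables are negative. For $d=1$ these are the Stieltjes and inverse Stieltjes families, and Arlinski\u{\i} and Hassi \cite{AH} proved that all of them are generated by nonnegative selfadjoint relations. Several variables occur when the spectral parameter takes different values on different parts of the underlying space, as it does for a network built from several kinds of components. Our purpose is to find all $d$ for which the representation theorems of \cite{AH} remain valid.

The classes in question are defined as follows.

\begin{definition}\label{defNev}
Linear relations $\cM(\lambda)$ in $\sM$, $\lambda\in\dC_+^d\cup\dC_-^d$, form a Nevanlinna family of $d$ variables if:
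\begin{enumerate}
\def\labelenumi{\rm (\roman{enumi})}
\item the values on $\dC_+^d$ are maximal dissipative;
\item $\cM(\bar\lambda)=\cM(\lambda)^*$;
\item the $\bB(\sM)$-valued function $(\cM(\lambda)+iI)^{-1}$ is holomorphic on $\dC_+^d$.
\end{enumerate}
A point $x\in\dR^d$ is regular for $\cM$ if the function in {\rm (iii)} continues holomorphically to a ball centered at $x$, and at the real points $y$ of this ball the continuation has the form $(\cM(y)+iI)^{-1}$ with selfadjoint relations $\cM(y)$.
\end{definition}

We write $\wt R_d(\sM)$ for this class and $\reg\cM$ for the set of regular points.

\begin{definition}\label{defSt}
A family $\cM\in\wt R_d(\sM)$ is a Stieltjes family (respectively, an inverse Stieltjes family) if every $x\in(-\infty,0)^d$ is regular and $\cM(x)\ge0$ (respectively, $\cM(x)\le0$).
\end{definition}

These two classes are denoted by $\wt\cS_d(\sM)$ and $\wt\cS_d^{(-1)}(\sM)$. To describe their representations consider a Hilbert space
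\begin{equation}\label{decomp}
\sH=\sM\oplus\sK,\qquad \sK=\sK_1\oplus\dots\oplus\sK_d,
\end{equation}
let $P_j$ be the orthogonal projection onto $\sK_j$, and put
\[
\lambda_\sK=\lambda_1P_1+\dots+\lambda_dP_d,\qquad
\Lambda(\mu,\lambda)=\mu P_\sM+\lambda_\sK,\qquad \mu\in\dC,\ \lambda\in\dC^d.
\]
A selfadjoint relation $\wt A$ in $\sH$ is called a \textit{realization} of $\cM\in\wt R_d(\sM)$ if
\begin{equation}\label{real}
P_\sM\bigl(\wt A-\Lambda(\mu,\lambda)\bigr)^{-1}\uphar\sM=-\bigl(\cM(\lambda)+\mu I\bigr)^{-1}
\end{equation}
for all $(\mu,\lambda)\in\dC_+^{1+d}\cup\dC_-^{1+d}$. A relation in $\sH$ is \textit{minimal} if no proper subspace containing $\sM$ reduces both this relation and all $P_j$. Every realization becomes minimal after restriction to the smallest such reducing subspace.

For $d=1$ and $\mu=\lambda$ the formula \eqref{real} is the usual compressed resolvent formula, and every Nevanlinna family has a minimal realization \cite{DHMS}. The main result of \cite{AH}, see Theorems 3.5--3.7 there, states that for $d=1$ the inverse Stieltjes families are exactly the families with a \textit{nonnegative} realization $\wt A$. The Stieltjes families are then represented by the images of $\wt A$ under the involutions
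\begin{equation}\label{transf}
\begin{split}
\sP_\sM&:\left\{\begin{bmatrix}\f\\ f\end{bmatrix},\begin{bmatrix}\f'\\ f'\end{bmatrix}\right\}\mapsto
\left\{\begin{bmatrix}\f'\\ f\end{bmatrix},\begin{bmatrix}\f\\ f'\end{bmatrix}\right\},\\
\sJ_\sM&:\left\{\begin{bmatrix}\f\\ f\end{bmatrix},\begin{bmatrix}\f'\\ f'\end{bmatrix}\right\}\mapsto
\left\{\begin{bmatrix}-i\f'\\ f\end{bmatrix},\begin{bmatrix}i\f\\ f'\end{bmatrix}\right\}
\end{split}
\end{equation}
of $(\sM\oplus\sK)^2$. The closed forms associated with these families were described later in \cite{AH2}, again for one variable.

For $d=2$ the existence of a selfadjoint realization is a consequence of Agler's theorem \cite{Ag}. Half-plane versions of that theorem can be found in \cite{ATY,BK,BPWW}, and a representation of a different kind, involving $d$ selfadjoint relations, is given in \cite{AN}. To obtain a \textit{nonnegative} realization one has to know that $\wt A-\Lambda(\mu,x)$ stays invertible at real points where the family is regular. Such information is available for rational inner functions, see \cite{AMY}. Bickel, Pascoe, and Tully-Doyle \cite{BPT}, building on \cite{BSV,BiK}, obtained it for scalar inner functions on the bidisk which extend continuously, with modulus one, to a set $\dT\times I$, where $I\subset\dT$ is open. They left the general case open.

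Two known problems are closely related. The first asks whether every homogeneous positive function of $n$ variables is a Schur complement of a linear pencil with nonnegative coefficients \cite{Be,KV}; in \cite{BK} it is stated as open for $n\ge3$. The second is McCarthy's Champagne conjecture \cite{BPT} on the passage from local to global matrix monotonicity on convex sets. It has been proved for rational functions of two variables on rectangles \cite{AMY}, and in \cite{BPT} for the functions described above and for perspective functions.

The results of the paper are the following.
\begin{itemize}
\item Every Nevanlinna family of two variables has a minimal realization such that, for real $(\mu,x)$, the relation $\wt A-\Lambda(\mu,x)$ is invertible \textit{precisely} when $x$ is regular and $\cM(x)+\mu I$ is invertible (Theorems \ref{exactS} and \ref{exactN}).

\item The representations of \cite{AH} exist for \textit{all} Stieltjes and inverse Stieltjes families of two variables, including unbounded and multivalued ones (Theorems \ref{mainR} and \ref{mainQ}). Unlike in one variable, minimal representations are not unique.

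\item For every $d$, an inverse Stieltjes family has a nonnegative realization if and only if it is matrix monotone (Theorem \ref{crit}).

\item For every $d\ge3$ there is a scalar rational inverse Stieltjes function which has a finite-dimensional selfadjoint realization but no nonnegative one (Theorem \ref{counter}).

\item The problem on linear pencils has an affirmative answer exactly for $n\le3$ (Theorem \ref{bess}), and the Champagne conjecture is true exactly for $d\le2$ (Theorem \ref{mcc}).
\end{itemize}

{\bf Notations.}
Hilbert spaces are complex and $\sM$ is separable. The bounded operators in $\sM$ form the algebra $\bB(\sM)$. By $\dC_\pm$, $\dD$, and $\dT$ we mean the open upper and lower half-planes, the open unit disk, and the unit circle. The Schur class $\bS_d(\sM)$ consists of the holomorphic contractive $\bB(\sM)$-valued functions on $\dD^d$. An operator or relation $B$ is called \textit{invertible} if $0$ belongs to its resolvent set $\rho(B)$. A subspace with orthogonal projection $P$ \textit{reduces} $B$ if $\{g,g'\}\in B$ implies $\{Pg,Pg'\}\in B$. Positive kernels are understood to be positive semidefinite. We use \cite{BHS} as a general reference for linear relations and their forms, and we shall often apply the following standard fact:
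\begin{equation}\label{accr}
B\ \text{maximal accretive},\quad L\ \text{bounded},\quad \RE L\ge\eps I>0
\quad\Longrightarrow\quad 0\in\rho(B+L).
\end{equation}

\section{Realizations of Nevanlinna families and the Schur class}

\subsection{Weyl families and Cayley transforms}
With a linear relation $B$ in the space \eqref{decomp} and a point $\lambda\in\dC^d$ associate the relation
\begin{equation}\label{weyl}
\cW_B(\lambda)=\left\{\{\f,-\f'\}:\ 
\left\{\begin{bmatrix}\f\\ f\end{bmatrix},\begin{bmatrix}\f'\\ \lambda_\sK f\end{bmatrix}\right\}\in B
\ \text{ for some } f\in\sK\right\}.
\end{equation}
For $d=1$ and selfadjoint $B$ this is the Weyl family of \cite{DHMS}. Writing $\f'=m+\mu\f$ in \eqref{weyl} one sees that
\begin{equation}\label{weylres}
P_\sM\bigl(B-\Lambda(\mu,\lambda)\bigr)^{-1}\uphar\sM=-\bigl(\cW_B(\lambda)+\mu I\bigr)^{-1}
\end{equation}
for all $\mu$ and $\lambda$, in the sense of relations. Thus a selfadjoint relation $\wt A$ is a realization of $\cM$ if and only if $\cW_{\wt A}=\cM$ on $\dC_+^d\cup\dC_-^d$.

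Let $\kappa(\lambda)=(\lambda-i)/(\lambda+i)$; on tuples $\kappa$ acts coordinatewise. The formulas
\begin{equation}\label{cayM}
\Theta(z)=I-2i(\cM(\lambda)+iI)^{-1},\quad
\cM(\lambda)=\bigl\{\{(I-\Theta(z))h,\,i(I+\Theta(z))h\}:h\in\sM\bigr\},
\end{equation}
where $z=\kappa(\lambda)$, define a bijection between $\wt R_d(\sM)$ and $\bS_d(\sM)$. Denote by $\reg\Theta$ the set of all $\tau\in\dT^d$ such that $\Theta$ continues holomorphically to a ball centered at $\tau$ and is unitary at the points of $\dT^d$ in this ball. Then
\begin{equation}\label{regreg}
x\in\reg\cM\iff\kappa(x)\in\reg\Theta,\qquad x\in\dR^d.
\end{equation}
Similarly, the selfadjoint relations $\wt A$ in $\sH$ correspond bijectively to the unitary operators $T$ in $\sH$ by
\begin{equation}\label{cayA}
\wt A=\bigl\{\{(T-I)g,\,i(T+I)g\}:g\in\sH\bigr\}.
\end{equation}
The transfer function $\Theta_T$ of $T$ and the open set $\cO(T)\supset\dD^d$ on which its defining formula makes sense are recalled in Appendix \ref{app}.

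\begin{lemma}\label{cayley}
Let $\wt A$ and $T$ be related by \eqref{cayA}, and let $\cM\in\wt R_d(\sM)$ correspond to $\Theta_T$ by \eqref{cayM}. Then:
\begin{enumerate}
\def\labelenumi{\rm (\roman{enumi})}
\item $\wt A$ is a realization of $\cM$;
\item if $x\in\dR^d$ and $\kappa(x)\in\cO(T)$, then $x\in\reg\cM$ and $\cM(x)=\cW_{\wt A}(x)$;
\item for $(\mu,x)\in\dR^{1+d}$ the relation $\wt A-\Lambda(\mu,x)$ is invertible if and only if $\kappa(x)\in\cO(T)$ and $-\mu\in\rho(\cM(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu,\lambda_1,\dots,\lambda_d\in\dC_+\cup\dR$, and put $z_0=\kappa(\mu)$, $z=\kappa(\lambda)$, $Z=\Lambda(z_0,z)$. By \eqref{cayA},
\begin{equation}\label{AL}
\wt A-\Lambda(\mu,\lambda)=\bigl\{\{(T-I)g,\,(\Lambda(\mu,\lambda)+iI)(I-ZT)g\}:g\in\sH\bigr\}.
\end{equation}
Hence the element of $\wt A$ given by $g=h\oplus k$ has the form required in \eqref{weyl} exactly when $k=z_\sK(T_{21}h+T_{22}k)$. If $z\in\cO(T)$, this equation has a unique solution $k$ for every $h\in\sM$, and $P_\sM Tg=\Theta_T(z)h$. Therefore
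\begin{equation}\label{WT}
\cW_{\wt A}(\lambda)=\bigl\{\{(I-\Theta_T(z))h,\,i(I+\Theta_T(z))h\}:h\in\sM\bigr\},\qquad z\in\cO(T).
\end{equation}

(i) By \eqref{WT}, $\cW_{\wt A}=\cM$ on $\dC_+^d$. For $(\mu,\lambda)\in\dC_\pm^{1+d}$ the relation $\wt A-\Lambda(\mu,\lambda)$ is invertible by \eqref{accr}. Taking adjoints in \eqref{weylres} gives the equality on $\dC_-^d$.

(ii) The function $\Theta_T$ is holomorphic on $\cO(T)$ and unitary on $\cO(T)\cap\dT^d$. Now apply \eqref{regreg} and \eqref{WT}.

(iii) If bounded operators $L_1,L_2$ satisfy $\ker L_1\cap\ker L_2=\{0\}$, then the relation formed by the pairs $\{L_1g,L_2g\}$ is invertible if and only if $L_2$ is invertible. Since $\kappa$ omits the value $1$, this applies to \eqref{AL}. Thus $\wt A-\Lambda(\mu,x)$ is invertible together with $I-ZT$, that is, together with $I-TZ$. For $z\in\cO(T)$ the same observation applies to
\[
\cM(x)+\mu I=\bigl\{\{(I-\Theta_T(z))h,\,(\mu+i)(I-z_0\Theta_T(z))h\}:h\in\sM\bigr\}.
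\]
The assertion now follows from Lemma \ref{block}.
\end{proof}

\subsection{Cyclic realizations of Schur functions on the bidisk}
Let $d=2$ and let $T$ be a unitary operator in $\sH=\sM\oplus\sK_1\oplus\sK_2$. Introduce the unitary operators
\[
T_w=T(P_\sM+P_1+wP_2),\qquad w\in\dT.
\]
In the space $L^2(\dT;\sH)$ let $\bT$ and $\bw$ be the multiplications by $T_w$ and by $w$. These are commuting unitary operators. The elements of $\sH$ are identified with constant functions.

\begin{definition}
The operator $T$ is called cyclic if
\[
\cspan\{\bT^m\bw^n\sM:\ m,n\in\dZ\}=L^2(\dT;\sH).
\]
\end{definition}

The construction in the next proposition applies the model of Berger, Coburn, and Lebow for two commuting isometries \cite{BCL} to the dilation of a Kor\'anyi--Puk\'anszky representing measure \cite{KP}. It is akin to the geometric proofs of Agler's theorem in \cite{BSV,BiK}. What matters here is that it produces a cyclic operator.

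\begin{proposition}\label{exist}
For every $\Theta\in\bS_2(\sM)$ there is a cyclic unitary operator $T$ with $\Theta_T=\Theta$.
\end{proposition}

\begin{proof}
Put
\[
G(z)=(I-z_1\Theta(z))^{-1}=\sum_{m,n\ge0}G_{mn}z_1^mz_2^n,\qquad z\in\dD^2.
\]
Then $G_{00}=I$, $G_{0n}=0$ for $n\ge1$, and
\begin{equation}\label{ReG}
G(z)+G(z)^*-I=G(z)^*\bigl(I-|z_1|^2\Theta(z)^*\Theta(z)\bigr)G(z)\ge0.
\end{equation}
Define $c(m,n)=G_{mn}$ and $c(-m,-n)=G_{mn}^*$ for $m,n\ge0$, and $c(m,n)=0$ for $mn<0$. For $0<r<1$ the operators $r^{|m|+|n|}c(m,n)$ are the Fourier coefficients of the nonnegative function obtained by putting $z=r\zeta$, $\zeta\in\dT^2$, in \eqref{ReG}. Letting $r\to1$ shows that $c$ is positive definite on $\dZ^2$. By Naimark's dilation theorem \cite[Theorem I.7.1]{SF} there are commuting unitary operators $U_1,U_2$ in a Hilbert space $\cH\supset\sM$ such that
\begin{equation}\label{naim}
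P_\sM U_1^mU_2^n\uphar\sM=c(m,n),\qquad \cH=\cspan\{U_1^mU_2^n\sM:\ m,n\in\dZ\}.
\end{equation}
Set
\[
W=U_1U_2^{-1},\qquad \sL=\cspan\{U_1^mU_2^{-n}\sM:\ m,n\ge0\},\qquad \sH=\sL\ominus W\sL.
\]
Both $U_2^{-1}\sL$ and $U_1\sL$ lie between $W\sL$ and $\sL$. Hence, with
\[
\sH_1=\sL\ominus U_2^{-1}\sL,\qquad \sK_2=U_2^{-1}\sL\ominus W\sL,
\]
one has the two decompositions
\[
\sH=\sH_1\oplus\sK_2=(U_1\sL\ominus W\sL)\oplus(\sL\ominus U_1\sL)=U_1\sH_1\oplus U_2\sK_2.
\]
Consequently,
\[
Th=U_1h_1+U_2h_2,\qquad h=h_1+h_2,\quad h_1\in\sH_1,\ h_2\in\sK_2,
\]
defines a unitary operator in $\sH$. Since $c(m,-n)=0$ for $m\ge0$ and $n\ge1$, the space $\sM$ is orthogonal to $U_2^{-1}\sL$. Thus $\sM\subset\sH_1$, and we put $\sK_1=\sH_1\ominus\sM$.

To compute the transfer function let $z\in\dD^2$ and $Z=\Lambda(z_1,z)$. Then $(I-TZ)h=(I-z_1U_1)h_1+(I-z_2U_2)h_2$, so that
\[
(I-z_1U_1)^{-1}(I-z_2U_2)^{-1}(I-TZ)h=(I-z_2U_2)^{-1}h_1+(I-z_1U_1)^{-1}h_2.
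\]
For $n\ge1$ one has $U_2^nh_1\perp\sL$ and $U_1^nh_2\in W\sL$. Hence the projection of the right-hand side onto $\sH$ equals $h$, and
\[
(I-TZ)^{-1}=P_\sH(I-z_1U_1)^{-1}(I-z_2U_2)^{-1}\uphar\sH.
\]
Compress this equality to $\sM$. By \eqref{SF} and \eqref{naim} the result is $(I-z_1\Theta_T(z))^{-1}=G(z)$, whence $\Theta_T=\Theta$.

Finally, the subspaces $W^k\sH$, $k\in\dZ$, are mutually orthogonal, so $J(w^kh)=W^kh$ defines an isometry $J$ from $L^2(\dT;\sH)$ into $\cH$ with $J\bw=WJ$. The identity $U_1h=Th_1+WTh_2$ shows that $J\bT=U_1J$. Therefore $J$ maps the closed span of the subspaces $\bT^m\bw^n\sM$ onto the closed span of the subspaces $U_1^mW^n\sM$, which is $\cH$. Since $J$ is injective, $T$ is cyclic.
\end{proof}

The next theorem is a two-variable counterpart of the description of the unimodular spectrum of a contraction by its characteristic function \cite[Theorem VI.4.1]{SF}.

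\begin{theorem}\label{exactS}
Let $\Theta\in\bS_2(\sM)$ and let $T$ be a cyclic unitary operator with $\Theta_T=\Theta$. Then
\[
\cO(T)\cap\dT^2=\reg\Theta.
\]
\end{theorem}

\begin{proof}
The inclusion $\cO(T)\cap\dT^2\subset\reg\Theta$ holds for every unitary $T$. Conversely, let $\tau\in\reg\Theta$.

We first normalize $\Theta(\tau)$. Let $V$ be unitary in $\sM$, and put $\wt V=V\oplus I_\sK$ and $T'=T\wt V$. Then $\cO(T')=\cO(T)$, $\Theta_{T'}=\Theta V$, and $T'_w=T_w\wt V$. The closed span of the subspaces $(\bT')^m\bw^n\sM$ contains $L^2(\dT;\sM)$ and is therefore invariant under $\wt V^{\pm1}$. It is then invariant under $\bT^{\pm1}$ as well as $\bw^{\pm1}$, so it is the whole space. Thus $T'$ is cyclic. Choosing $V=-\bar\tau_1\Theta(\tau)^*$, we may assume that $\tau_1\Theta(\tau)=-I$.

Now $G(z)=(I-z_1\Theta(z))^{-1}$ is holomorphic near $\tau$. By the equality in \eqref{ReG} there are open arcs $\Delta\ni\tau_1$ and $\Delta'\ni w_0:=\tau_2/\tau_1$ such that $G+G^*-I$ is continuous and vanishes at all points $(\zeta,\zeta w)$ with $\zeta\in\Delta$, $w\in\Delta'$. According to \eqref{SF},
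\[
P_\sM(I-\zeta T_w)^{-1}\uphar\sM=G(\zeta,\zeta w),\qquad \zeta\in\dD.
\]
Hence, if $E_w$ is the spectral measure of $T_w$ and $\f\in\sM$, then
\[
\bigl((G+G^*-I)(\zeta,\zeta w)\f,\f\bigr)=\int_\dT\frac{1-|\zeta|^2}{|1-\zeta\sigma|^2}\,d(E_w(\sigma)\f,\f).
\]
For $w\in\Delta'$ this Poisson integral extends continuously by zero to $\Delta$. Consequently
\[
E_w(\Delta^*)\sM=\{0\},\qquad w\in\Delta',\qquad \text{where } \Delta^*=\{\bar\zeta:\zeta\in\Delta\}.
\]
Take continuous functions $\chi$ and $\psi$ on $\dT$, supported in $\Delta^*$ and $\Delta'$, with $\chi(\bar\tau_1)=\psi(w_0)=1$. The operator $\psi(\bw)\chi(\bT)$ annihilates $\sM$ and commutes with $\bT$ and $\bw$. Since $T$ is cyclic, it is zero. But it is the multiplication by the norm continuous function $\psi(w)\chi(T_w)$, so this function vanishes at \textit{every} $w$. In particular $\chi(T_{w_0})=0$, which implies $\bar\tau_1\in\rho(T_{w_0})$. Thus
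\[
I-T\Lambda(\tau_1,\tau)=I-\tau_1T_{w_0}
\]
is invertible, and $\tau\in\cO(T)$ by Lemma \ref{block}.
\end{proof}

\subsection{Nevanlinna families of two variables}
In terms of linear relations the preceding results take the following form.

\begin{theorem}\label{exactN}
Every $\cM\in\wt R_2(\sM)$ has a minimal realization $\wt A$ such that for all $\mu\in\dR$ and $x\in\dR^2$
\begin{equation}\label{exact}
0\in\rho\bigl(\wt A-\Lambda(\mu,x)\bigr)\iff x\in\reg\cM\ \text{ and }\ -\mu\in\rho(\cM(x)).
\end{equation}
At all such points the formula \eqref{real} holds with $\lambda=x$.
\end{theorem}

\begin{proof}
Define $\Theta$ by \eqref{cayM}, take $T$ from Proposition \ref{exist}, and define $\wt A$ by \eqref{cayA}. By Theorem \ref{exactS} and \eqref{regreg}, the conditions $\kappa(x)\in\cO(T)$ and $x\in\reg\cM$ are equivalent. Hence everything except minimality follows from Lemma \ref{cayley} and \eqref{weylres}. If a subspace $\sH'\supset\sM$ reduces $\wt A$, $P_1$, and $P_2$, then it reduces every $T_w$. Thus $L^2(\dT;\sH')$ reduces $\bT$ and $\bw$, and $\sH'=\sH$ because $T$ is cyclic.
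\end{proof}

\section{Representations by nonnegative selfadjoint relations}

In this section the representation theorems are proved for two variables. Then the representable families are characterized for arbitrary $d$, and this characterization is used to show that the theorems do not extend to three variables.

\subsection{Stieltjes and inverse Stieltjes families of two variables}
The role of the cut plane is played by the domain
\[
\cD_d=\bigcup_{|\theta|<\pi/2}\bigl\{\lambda\in\dC^d:\ \RE(e^{i\theta}\lambda_j)<0,\ j=1,\dots,d\bigr\}.
\]
It contains $\dC_\pm^d$ and the product of the left half-planes, and $\cD_1=\dC\setminus[0,\infty)$. The direct statement holds in any number of variables.

\begin{lemma}\label{direct}
Let $\wt A$ be a nonnegative selfadjoint relation in the space \eqref{decomp} and let $\cR=\cW_{\wt A}$. Then $\wt A-\Lambda(\mu,\lambda)$ is invertible for $(\mu,\lambda)\in\cD_{1+d}$, the function $(I-\cR(\lambda))^{-1}$ is $\bB(\sM)$-valued and holomorphic on $\cD_d$, and $\cR\in\wt\cS_d^{(-1)}(\sM)$.
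\end{lemma}

\begin{proof}
For $|\theta|<\pi/2$ the relation $e^{i\theta}\wt A$ is maximal accretive, so the first assertion follows from \eqref{accr}. The second follows from \eqref{weylres} with $\mu=-1$. By Lemma \ref{cayley}, $\cR$ is a Nevanlinna family, every $x\in(-\infty,0)^d$ is regular, and the value of the continuation at $x$ is $\cW_{\wt A}(x)$. If $\{\f,-\f'\}\in\cW_{\wt A}(x)$ and $f$ is as in \eqref{weyl}, then $(\f',\f)+(x_\sK f,f)\ge0$. Hence $(\f',\f)\ge0$, that is, $\cR(x)\le0$.
\end{proof}

For two variables the converse is true.

\begin{theorem}\label{mainR}
A family $\cR\in\wt R_2(\sM)$ is an inverse Stieltjes family if and only if it has a nonnegative realization $\wt A$. In this case $(I-\cR(\lambda))^{-1}$ continues holomorphically to $\cD_2$, and
\[
P_\sM\bigl(\wt A-\mu P_\sM-\lambda_1P_1-\lambda_2P_2\bigr)^{-1}\uphar\sM
=-\bigl(\cR(\lambda)+\mu I\bigr)^{-1},\qquad (\mu,\lambda)\in\cD_3.
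\]
The relation $\wt A$ can be chosen to be minimal and to satisfy \eqref{exact} with $\cM=\cR$.
\end{theorem}

\begin{proof}
Let $\cR\in\wt\cS_2^{(-1)}(\sM)$ and let $\wt A$ be the realization from Theorem \ref{exactN}. If $t<0$, then $(t,t)\in\reg\cR$, and $-t\in\rho(\cR(t,t))$ because $\cR(t,t)\le0$. By \eqref{exact} the relation $\wt A-\Lambda(t,(t,t))=\wt A-tI$ is invertible. Thus $(-\infty,0)\subset\rho(\wt A)$ and $\wt A\ge0$. The remaining assertions are contained in Lemma \ref{direct} and \eqref{weylres}.
\end{proof}

Put $\wh J_\sM=(-I_\sM)\oplus I_\sK$. A relation $\wh B$ is called $\wh J_\sM$-selfadjoint if $\wh B=\wh J_\sM\wh B^*\wh J_\sM$. By \cite[Propositions 2.1 and 2.2]{AH}, the involution $\sP_\sM$ maps the nonnegative selfadjoint relations onto the maximal accretive $\wh J_\sM$-selfadjoint relations, and $\sJ_\sM$ preserves selfadjointness.

\begin{theorem}\label{mainQ}
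Let $\cQ\in\wt\cS_2(\sM)$. Then $(\cQ(\lambda)+I)^{-1}$ continues holomorphically to $\cD_2$, and in some space $\sM\oplus\sK_1\oplus\sK_2$ there exist:
\begin{enumerate}
\item a minimal, maximal accretive, $\wh J_\sM$-selfadjoint relation $\wh B$ such that
\[
P_\sM\bigl(\wh B-\Lambda(\mu,\lambda)\bigr)^{-1}\uphar\sM=\bigl(\cQ(\lambda)-\mu I\bigr)^{-1},
\qquad \RE\mu,\ \RE\lambda_1,\ \RE\lambda_2<0;
\]
\item a minimal realization $\wh A$ of $\cQ$ such that $\sJ_\sM(\wh A)$ is nonnegative.
\end{enumerate}
One can take $\wh A=\sJ_\sM\sP_\sM(\wh B)$. Conversely, every relation of either type determines a Stieltjes family in this way.
\end{theorem}

\begin{proof}
Replacing $\cM$ by $-\cM^{-1}$ in \eqref{cayM} replaces $\Theta$ by $-\Theta$. Hence this operation preserves regular points and interchanges $\wt\cS_d(\sM)$ and $\wt\cS_d^{(-1)}(\sM)$. Let $\wt A$ be a minimal nonnegative realization of $\cR=-\cQ^{-1}$, and put $\wh B=\sP_\sM(\wt A)$ and $\wh A=\sJ_\sM(\wt A)$. The identity $(\cQ+I)^{-1}=I-(I-\cR)^{-1}$ gives the continuation. It is immediate from \eqref{transf} and \eqref{weyl} that
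\[
\cW_{\wh B}=\cW_{\wt A}^{-1}=-\cQ,\qquad \cW_{\wh A}=-\cW_{\wt A}^{-1}=\cQ.
\]
Both representations now follow from \eqref{weylres}; the inverse in (1) is bounded by \eqref{accr}. A subspace containing $\sM$ reduces one of $\wt A$, $\wh A$, $\wh B$ precisely when it reduces the other two, which gives minimality. For the converse apply Lemma \ref{direct} to $\sP_\sM(\wh B)$ or to $\sJ_\sM(\wh A)$.
\end{proof}

\begin{remark}
The uniqueness assertion in \cite[Theorem 3.6]{AH} does not extend to two variables. Let $\sM=\sK_1=\sK_2=\dC$ and
\[
\wt A_\pm=\begin{bmatrix}3&1&1\\ 1&3&\pm i\\ 1&\mp i&3\end{bmatrix}.
\]
These matrices are positive definite and minimal. Each is the transpose of the other, so they realize the same scalar function. They are not equivalent under a diagonal unitary matrix, since such an equivalence preserves the product of the entries in the positions $(1,2)$, $(2,3)$, and $(3,1)$.
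\end{remark}

\subsection{A criterion for an arbitrary number of variables}
By a \textit{commuting tuple in} $E\subset\dR^d$ we mean a tuple $X=(X_1,\dots,X_d)$ of commuting Hermitian $n\times n$ matrices whose joint eigenvalues $x^k$ lie in $E$. Let $\Pi_k$ be the joint spectral projections. For an operator function $\Phi$ on $E$ put $\Phi(X)=\sum_k\Phi(x^k)\otimes\Pi_k$. If the values of $\Phi$ are relations, $\Phi(X)$ is the corresponding orthogonal sum. We write $X\le Y$ if $X_j\le Y_j$ for all $j$, and call $\Phi$ \textit{matrix monotone on} $E$ if $\Phi(X)\le\Phi(Y)$ for all commuting tuples $X\le Y$ in $E$, of any size. The matrices $X_j$ need not commute with the matrices $Y_k$. This is the global monotonicity of \cite{AMY}.

For nonnegative selfadjoint relations $H_1\le H_2$ means $(H_2+I)^{-1}\le(H_1+I)^{-1}$. Equivalently, the closed quadratic form of $H_1$ is majorized by that of $H_2$, the forms being $+\infty$ outside their domains; see \cite[Section 5.2]{BHS}.

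\begin{lemma}\label{star}
Let $\wt A$ be a selfadjoint relation in the space \eqref{decomp}, let $\mu\in\dR$, and let $E\subset\dR^d$ be a star-shaped set on which $\wt A-\Lambda(\mu,x)$ is invertible. Then $R(x)=(\wt A-\Lambda(\mu,x))^{-1}$ is matrix monotone on $E$.
\end{lemma}

\begin{proof}
Let $E$ be star-shaped with respect to $a$, and let $X\le Y$ be commuting tuples in $E$. For $0\le r\le1$ the tuples $X^r=(1-r)aI+rX$ and $Y^r=(1-r)aI+rY$ are again commuting tuples in $E$. Since
\[
R(X)=\Bigl((\wt A-\mu P_\sM)\otimes I-\sum_jP_j\otimes X_j\Bigr)^{-1},
\]
the resolvent identity gives, with $D=\sum_jP_j\otimes(Y_j-X_j)\ge0$,
\begin{equation}\label{resid}
R(Y^r)-R(X^r)=rR(X^r)DR(Y^r)=rR(Y^r)DR(X^r).
\end{equation}
It follows that the bounded selfadjoint operator $N_r=I+rD^{1/2}R(Y^r)D^{1/2}$ is invertible, with inverse $I-rD^{1/2}R(X^r)D^{1/2}$. As $N_r$ is norm continuous in $r$ and $N_0=I$, its spectrum remains in $(0,\infty)$. Applying \eqref{resid} twice with $r=1$ one obtains
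\[
R(Y)-R(X)=R(X)D^{1/2}N_1D^{1/2}R(X)\ge0. \qedhere
\]
\end{proof}

For scalar functions the connection between monotonicity on the orthant and Schur complements of nonnegative pencils is due to P\'alfia \cite{Pa}. The next theorem is a version for relations. Its proof combines the dilation argument of \cite[Proposition 2.1]{Pa} with a cone separation of the type used in \cite{Ag}.

\begin{theorem}\label{crit}
Let $\cR\in\wt\cS_d^{(-1)}(\sM)$, $d\ge1$, and put $\cF(x)=-\cR(-x)$ for $x\in(0,\infty)^d$. Let $\cG$ be the set of all triples $(x,\f,\f')$ with $\{\f,\f'\}\in\cF(x)$. The following are equivalent:
\begin{enumerate}
\def\labelenumi{\rm (\roman{enumi})}
\item $\cR$ has a nonnegative realization;
\item $\cF$ is matrix monotone on $(0,\infty)^d$;
\item there are positive scalar kernels $K_0,\dots,K_d$ on $\cG$ such that
\begin{equation}\label{kern}
(\f',\psi)=K_0(a,b)+\sum_{j=1}^dx_jK_j(a,b),\qquad a=(x,\f,\f'),\ b=(y,\psi,\psi')\in\cG.
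\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii) By Lemma \ref{direct} one may apply Lemma \ref{star} with $\mu=-1$ and $E=(-\infty,0)^d$. If $X\le Y$ are commuting tuples in $(0,\infty)^d$, then $R(-Y)\le R(-X)$. Compression to $\sM\otimes\dC^n$ gives $(\cF(Y)+I)^{-1}\le(\cF(X)+I)^{-1}$.

(ii)$\Rightarrow$(iii) Put $x_0=1$. The identity \eqref{kern} forces $K_j(a,a)\le(\f',\f)/x_j$, and this bounds all values of the kernels. By Tikhonov's theorem it therefore suffices to solve \eqref{kern} on a finite set of triples $(x^k,\f_k,\f'_k)$, $k=1,\dots,n$. Let
\[
X_0=I,\qquad X_j={\rm diag}\,(x_j^1,\dots,x_j^n),\qquad N=\bigl[(\f_k',\f_l)\bigr]_{k,l=1}^n.
\]
We must show that $N$ lies in the convex cone $\{\sum_{j=0}^dX_jK_j:K_j\ge0\}$. This cone is closed, since the trace of $\sum_j X_jK_j$ controls the traces of all $K_j$. By the separation theorem it is enough to prove that $\RE\tr(\Gamma N)\ge0$ for every matrix $\Gamma$ with
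\[
\Gamma X_j+X_j\Gamma^*\ge0,\qquad j=0,\dots,d.
\]
Adding an arbitrarily small positive multiple of $I$ to $\Gamma$, we may assume that these matrices are positive definite.

For small $\eps>0$ the matrix $V=I-\eps\Gamma^*$ satisfies $V^*X_jV<X_j$ for $j=0,\dots,d$. In particular $V^*V<I$, so
\[
S=\begin{bmatrix}V\\ (I-V^*V)^{1/2}\end{bmatrix}:\dC^n\to\dC^{2n}
\]
is an isometry. For $\delta,t>0$ define commuting tuples in $(0,\infty)^d$ by
\[
X_j'=X_j\oplus\delta I,\qquad Y_j=SX_jS^*+t(I-SS^*),\qquad j=1,\dots,d.
\]
Choose $\delta$ so small that $S^*X_j'S<X_j$ for all $j$. The block decomposition along the range of $S$ then shows that $X'\le Y$ for large $t$.

Let $\mathfrak f_X$ denote the closed form of $\cF(X)$, and put $\xi=\sum_k\f_k\otimes e_k$ and $\xi'=\sum_k\f'_k\otimes e_k$, where $e_k$ is the standard basis of $\dC^n$. Then $\{\xi,\xi'\}\in\cF(X)$. Using first $\cF\ge0$ and then (ii), we get
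\[
\mathfrak f_X[(I\otimes V)\xi]\le\mathfrak f_{X'}[(I\otimes S)\xi]\le\mathfrak f_Y[(I\otimes S)\xi]=\mathfrak f_X[\xi]<\infty.
\]
Hence $\zeta=(I\otimes\Gamma^*)\xi$ lies in the form domain, and
\[
\mathfrak f_X[\xi]\ge\mathfrak f_X[\xi-\eps\zeta]\ge\mathfrak f_X[\xi]-2\eps\RE(\xi',\zeta).
\]
Thus $\RE\tr(\Gamma N)=\RE(\xi',\zeta)\ge0$.

(iii)$\Rightarrow$(i) Write $K_j(a,b)=(V_j(a),V_j(b))$ with vectors in Hilbert spaces $\sK_j$, $j=1,\dots,d$. For $a=(x,\f,\f')$ put
\[
g_a=\f\oplus\bigoplus_{j=1}^dV_j(a),\qquad g_a'=\f'\oplus\bigoplus_{j=1}^d(-x_jV_j(a)).
\]
By \eqref{kern}, $(g_a',g_b)=K_0(a,b)$. The pairs $\{g_a,g_a'\}$ therefore span a nonnegative relation. Let $\wt A$ be a nonnegative selfadjoint extension of it, for instance the Friedrichs extension. By \eqref{weyl}, $\cR(-x)\subset\cW_{\wt A}(-x)$ for all $x\in(0,\infty)^d$. Both relations are selfadjoint, the second by Lemma \ref{direct}, so they are equal. The continuations of $(\cR+iI)^{-1}$ and $(\cW_{\wt A}+iI)^{-1}$ thus agree on an open subset of $\dR^d$, and hence $\cR=\cW_{\wt A}$ on $\dC_+^d$ and on $\dC_-^d$.
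\end{proof}

\subsection{A counterexample in three variables}
The obstruction to \eqref{kern} will be a nonnegative polynomial which is not a sum of squares. Conditions of this type are familiar for finite-dimensional pencils, see \cite{KPV}. The following lemma makes no assumption on the dimension.

\begin{lemma}\label{sos}
Let $f=P/Q$, where $P$ and $Q$ are real forms in $n$ variables of degrees $m+1$ and $m$, and $Q$ has no zeros in $(0,\infty)^n$. Suppose that there are Hilbert space valued functions $V_j$ such that
\begin{equation}\label{homk}
f(x)=\sum_{j=1}^nx_j(V_j(x),V_j(y)),\qquad x,y\in(0,\infty)^n.
\end{equation}
Then each polynomial $Q^2\,\partial f/\partial x_j$ is a sum of squares of real polynomials.
\end{lemma}

\begin{proof}
The functions $V_j$ are continuous, because
\[
\sum_jx_j\|V_j(y)-V_j(x)\|^2=\sum_jx_j\|V_j(y)\|^2-f(x)\le f(y)\max_j\frac{x_j}{y_j}-f(x).
\]
Interchanging $x$ and $y$ in \eqref{homk}, conjugating, and subtracting, one gets
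\[
f(x)-f(y)=\sum_j(x_j-y_j)(V_j(x),V_j(y)).
\]
In particular, $\partial f/\partial x_j=\|V_j\|^2$. For $x,e\in(0,\infty)^n$ and $t\ge0$ let $\gamma(t)=Q(x+te)\bigoplus_je_j^{1/2}V_j(x+te)$. Then
\[
(\gamma(t),\gamma(t'))=\frac{P(x+te)Q(x+t'e)-P(x+t'e)Q(x+te)}{t-t'},
\]
and by continuity $(\gamma(t),\gamma(t'))$ is a polynomial in $t\ge0$ of degree at most $m$. The difference between $\gamma(t)$ and its Lagrange interpolation polynomial at $m+1$ nodes is therefore orthogonal to all values of $\gamma$, and so it is zero.

Apply this to $n$ linearly independent directions $e$. On an open subset of the orthant, $QV_j$ is then a polynomial of degree at most $m$ in each of $n$ linear coordinates separately, hence a polynomial. Its coefficients span a finite-dimensional space. Expanding $\|QV_j\|^2=Q^2\,\partial f/\partial x_j$ in an orthonormal basis of that space proves the lemma.
\end{proof}

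For $z\in\dC^3$ put
\[
t=z_1+z_2+z_3,\qquad y=(y_1,y_2)=\tfrac13(z_1,z_2),\qquad y\cdot y=y_1^2+y_2^2,
\]
\[
q(z)=t^2-y\cdot y,\qquad \alpha(z)=t-\frac{t\,(y\cdot y)}{q(z)},
\]
and, for $c>0$, consider the form of Motzkin type
\[
p(z)=z_1^4z_2^2+z_1^2z_2^4+z_3^6-c\,z_1^2z_2^2z_3^2.
\]
The example is built from the function
\begin{equation}\label{example}
f(s,z)=\alpha(z)-\eta\,\frac{p(z)}{Q(s,z)},\qquad Q(s,z)=q(z)^2\bigl(s+\alpha(z)\bigr),\qquad \eta>0.
\end{equation}
Here $Q$ and $Qf$ are real forms of degrees $5$ and $6$ in four variables. Let
\[
\Omega_n=\bigcup_{\theta\in\dR}e^{i\theta}\dC_+^n.
\]

\begin{proposition}\label{constr}
The positive constants $c$ and $\eta$ can be chosen so that the following statements hold.
\begin{enumerate}
\item $Q$ has no zeros in $\Omega_4$, and there are rational functions $V_1,V_2,V_3$ with values in $\dC^{28}$, holomorphic on $\Omega_4$, such that for real $s$ and $(s,z),(s,z')\in\Omega_4$
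\begin{equation}\label{agler}
f(s,z)-\overline{f(s,z')}=\sum_{j=1}^3(z_j-\bar z_j')\bigl(V_j(s,z),V_j(s,z')\bigr).
\end{equation}
\item $\IM f\ge0$ on $\dC_+^4$.
\item $Q^2\,\partial f/\partial s$ is not a sum of squares of real polynomials.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) \textit{A decomposition of $\alpha$.} In $\dC^7=\dC\oplus\dC^2\oplus(\dC^2\otimes\dC^2)$ define contractions $L_j(a,\xi,\Xi)=(0,ae_j,e_j\otimes\xi)$, $j=1,2$, where $e_1,e_2$ is the standard basis of $\dC^2$. The real symmetric matrices
\[
A_j=I-\tfrac13(L_j+L_j^*),\quad j=1,2,\qquad A_3=I,
\]
are positive definite. Put
\[
v(z)=\Bigl(1,\ \frac{ty}{q},\ \frac{y\otimes y}{q}\Bigr).
\]
Since
\[
\sum_{j=1}^2y_j(L_j+L_j^*)v=\Bigl(\frac{t\,(y\cdot y)}{q},\ \frac{t^2y}{q},\ \frac{t\,y\otimes y}{q}\Bigr),
\]
one has $\sum_{j=1}^3z_jA_jv(z)=(\alpha(z),0,0)$. The first entry of $v$ is $1$, and therefore
\begin{equation}\label{alpha}
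\alpha(z)-\overline{\alpha(z')}=\sum_j(z_j-\bar z_j')\,v(z')^*A_jv(z).
\end{equation}
The form $q$ is the determinant of the pencil $\left[\begin{smallmatrix}t+y_1&y_2\\ y_2&t-y_1\end{smallmatrix}\right]$, in which the coefficients of $z_1,z_2,z_3$ are positive definite. Hence $q\ne0$ on $\dC_+^3$, and $\IM\alpha>0$ there by \eqref{alpha}. Thus $Q\ne0$ on $\dC_+^4$ and, by homogeneity, on $\Omega_4$. Note also that the entries $q$, $ty_j$, $y_jy_k$ of $qv$ span the space of all quadratic forms in $z$.

\textit{A decomposition of cubics divided by $q$.} Put
\[
g_1=z_1^2z_2,\quad g_2=z_1z_2^2,\quad g_3=z_3^3,\quad g_4=z_1z_2z_3,\qquad E_k=g_k/q,
\]
and $(\eps_1,\eps_2,\eps_3,\eps_4)=(1,1,1,-c)$, so that $p/q^2=\sum_k\eps_kE_k^2$. We claim that there are real symmetric matrices $B_{kj}$ with
\begin{equation}\label{polar}
E_k(z)-\overline{E_k(z')}=\sum_j(z_j-\bar z_j')\,v(z')^*B_{kj}v(z).
\end{equation}
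This is a polarization identity of the kind used by Bessmertny\u{\i} \cite{Be,Be2}. Write $w=\bar z'$. The product of a cubic monomial in $z$ and a quadratic monomial in $w$ can be arranged as $z_{k_1}w_{k_2}z_{k_3}w_{k_4}z_{k_5}$. Interchange the letters $z$ and $w$ in one factor at a time, from left to right. Each step changes the product by $\pm(z_j-w_j)$ times a monomial of degree two in $z$ and of degree two in $w$. Consequently
\[
g_k(z)q(w)-g_k(w)q(z)=\sum_j(z_j-w_j)\,b_{kj}(z,w)
\]
with real forms $b_{kj}$ of bidegree $(2,2)$. Division by $q(z)q(w)$ gives \eqref{polar} with real matrices. Interchanging $z$ and $w$ shows that their transposes serve as well, and averaging makes them symmetric.

\textit{A decomposition of $f$.} Let $h=1/(s+\alpha(z))$ and $u_k=E_khv$. In the following formulas a prime indicates the value at a second point $(s',z')\in\Omega_4$. One has
\[
\overline{E_k'^{\,2}h'}-E_k^2h
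=(s-\bar s'+\alpha-\bar\alpha')\,E_kh\,\overline{E_k'h'}
-(E_k-\overline{E_k'})\bigl(E_kh+\overline{E_k'h'}\bigr).
\]
Together with \eqref{alpha} and \eqref{polar} this gives
\begin{equation}\label{full}
f(s,z)-\overline{f(s',z')}=(s-\bar s')K_0+\sum_{j=1}^3(z_j-\bar z_j')K_j,
\end{equation}
where
\[
K_0=\eta\,h\bar h'\sum_{k=1}^4\eps_kE_k\overline{E_k'},\qquad
K_j=v'^*A_jv+\eta\sum_{k=1}^4\eps_k\bigl(u_k'^*A_ju_k-v'^*B_{kj}u_k-u_k'^*B_{kj}v\bigr).
\]
The term with the negative coefficient $\eps_4$ in $K_j$ can be absorbed by the others. Indeed,
\[
g_4\,z_1z_l=g_1\,z_3z_l,\qquad g_4\,z_2z_l=g_2\,z_3z_l,\qquad g_4\,z_3^2=g_3\,z_1z_2,
\]
so the product of $g_4$ with any quadratic form is a combination of $g_1,g_2,g_3$ with quadratic coefficients. Since the entries of $qv$ span the quadratic forms, $u_4=Lu$, where $u=u_1\oplus u_2\oplus u_3$ and $L$ is a constant matrix independent of $c$ and $\eta$. Hence
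\[
K_j=\begin{bmatrix}v'\\ u'\end{bmatrix}^*M_j\begin{bmatrix}v\\ u\end{bmatrix},\qquad
M_j=\begin{bmatrix}A_j&-\eta C_j\\ -\eta C_j^*&\eta D_j\end{bmatrix},\qquad j=1,2,3,
\]
with
\[
C_j=\begin{bmatrix}B_{1j}&B_{2j}&B_{3j}\end{bmatrix}-cB_{4j}L,\qquad
D_j=(A_j\oplus A_j\oplus A_j)-cL^*A_jL.
\]
Fix $c\in(0,3]$ so small that all $D_j$ are positive definite. Then fix $\eta>0$ so small that all $D_j-\eta C_j^*A_j^{-1}C_j$ are positive definite. Now $M_j>0$, and \eqref{agler} holds with $V_j=M_j^{1/2}(v\oplus u)$.

(2) By the inequality of arithmetic and geometric means, $|g_1|^2+|g_2|^2+|g_3|^2\ge3|g_4|^2$. Thus for $(s',z')=(s,z)$ all four numbers $K_0,\dots,K_3$ in \eqref{full} are nonnegative.

(3) By \eqref{example}, $Q^2\,\partial f/\partial s=\eta q^2p$. Suppose that this is a sum of squares. Fixing $s$, we get $q^2p=\sum_lr_l^2$ with real polynomials $r_l(z)$. Each $r_l$ vanishes on the real zeros of $q$. Since $q$ is a nondegenerate indefinite ternary quadratic form, it divides each $r_l$. Thus $p$ itself is a sum of squares.

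This is excluded by Motzkin's classical argument. The exponents occurring in the squared polynomials must lie in one half of the Newton polytope of $p$ \cite{Re}, that is, in the triangle with vertices $(2,1,0)$, $(1,2,0)$, $(0,0,3)$. Its only other lattice point is $(1,1,1)$, so these polynomials are linear combinations of $g_1,\dots,g_4$. Among the products $g_kg_l$ only $g_4^2$ equals $z_1^2z_2^2z_3^2$. The coefficient of this monomial in $p$ would then be nonnegative, whereas it is $-c$.
\end{proof}

We can now show that the restriction to two variables in Theorems \ref{mainR} and \ref{mainQ} is necessary, even if a selfadjoint realization is assumed to exist.

\begin{theorem}\label{counter}
Let $d\ge3$ and let $f$ be as in Proposition \ref{constr}. Then
\[
\cR(\lambda)=f(-1,\lambda_1,\lambda_2,\lambda_3)
\]
is a rational function of the class $\wt\cS_d^{(-1)}(\dC)$ with the following properties:
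\begin{enumerate}
\item $\cR$ has a realization in a finite-dimensional space;
\item $\cR$ is not matrix monotone on $(-\infty,0)^d$;
\item $\cR$ has no nonnegative realization, and the Stieltjes family $-\cR^{-1}$ has no representation of either type described in Theorem \ref{mainQ}.
\end{enumerate}
\end{theorem}

\begin{proof}
The function $\cR$ has real coefficients and is holomorphic on $\cD_d$. By \eqref{agler}, $\IM\cR\ge0$ on $\dC_+^d$. For $x\in(0,\infty)^4$ one has $f(x)=\IM f(ix)\ge0$. Since $f$ is odd, $\cR\le0$ on $(-\infty,0)^d$. Thus $\cR\in\wt\cS_d^{(-1)}(\dC)$.

(1) Let $\sK_j=\dC^{28}$ for $j\le3$ and $\sK_j=\{0\}$ for $j>3$. For $\lambda\in\dC_+^3$ put
\[
g_\lambda=1\oplus\bigoplus_{j=1}^3V_j(-1,\lambda),\qquad
g'_\lambda=(-\cR(\lambda))\oplus\bigoplus_{j=1}^3\lambda_jV_j(-1,\lambda).
\]
By \eqref{agler} the pairs $\{g_\lambda,g_\lambda'\}$ span a symmetric relation. As the space is finite-dimensional, this relation has a selfadjoint extension $\wt A$. The maximal dissipative relation $\cW_{\wt A}(\lambda)$ in $\dC$ contains $\{1,\cR(\lambda)\}$ and so equals $\cR(\lambda)$.

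(2) It suffices to treat $d=3$, since commuting triples can be completed by scalar matrices. Suppose that $\cR$ is matrix monotone. Then so is $-\cR(-x)=f(1,x)$ on $(0,\infty)^3$. Restricting the kernels of Theorem \ref{crit} to the triples $(x,1,f(1,x))$, we obtain positive kernels $K_j$ on $(0,\infty)^3$ with $f(1,x)=K_0(x,x')+\sum_jx_jK_j(x,x')$. By homogeneity,
\[
f(s,x)=sK_0\Bigl(\frac xs,\frac{x'}{s'}\Bigr)+\sum_{j=1}^3x_jK_j\Bigl(\frac xs,\frac{x'}{s'}\Bigr),
\qquad (s,x),(s',x')\in(0,\infty)^4.
\]
This is a representation of the form \eqref{homk}. Lemma \ref{sos} now contradicts Proposition \ref{constr} (3).

(3) The first assertion follows from (2) and Theorem \ref{crit}. The second reduces to the first by the involutions \eqref{transf}, as in the proof of Theorem \ref{mainQ}.
\end{proof}

\section{Linear pencils and matrix monotone functions}

The preceding results are now applied to the two problems mentioned in the Introduction.

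\subsection{The Bessmertny\u{\i} class}
Following \cite{KV,BK}, let $\cP_n(\sM)$ be the class of holomorphic $\bB(\sM)$-valued functions $f$ on $\Omega_n$ such that $f(az)=af(z)$ for $a\in\dC\setminus\{0\}$, $f(\bar z)=f(z)^*$, and $\RE f(z)\ge0$ when all $\RE z_j>0$. The Bessmertny\u{\i} class $\cB_n(\sM)\subset\cP_n(\sM)$ consists of the Schur complements
\begin{equation}\label{long}
f(z)=A_{11}(z)-A_{12}(z)A_{22}(z)^{-1}A_{21}(z)
\end{equation}
of pencils $A(z)=\sum_jz_jA_j$, where the $A_j$ are bounded nonnegative operators in some space $\sM\oplus\cH$ and $A_{22}(z)$ is invertible on $\Omega_n$. For $n\le2$ the two classes are known to coincide; see \cite{KV,BK}.

\begin{theorem}\label{bess}
Let $\sM\ne\{0\}$. Then:
\begin{enumerate}
\item $\cB_3(\sM)=\cP_3(\sM)$;
\item $\cB_n(\sM)\ne\cP_n(\sM)$ for every $n\ge4$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $f(z_0,z_1,z_2)$ belong to $\cP_3(\sM)$. Then $\IM f\ge0$ on $\dC_+^3$ and, by continuity, at the points $(-1,\lambda)$ with $\lambda\in\dC_+^2$. Hence $\cR(\lambda)=f(-1,\lambda)=-f(1,-\lambda)$ is an inverse Stieltjes family. Let $\wt A$ be a nonnegative realization of $\cR$, which exists by Theorem \ref{mainR}. Put
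\[
C=(\wt A+I)^{-1},\qquad \pi=P_\sM C^{1/2}:\sH\to\sM,\qquad
L(z)=z_0(I-C)+\sum_{j=1}^2z_jC^{1/2}P_jC^{1/2}.
\]
Since $0\le C\le I$, the pencil $L$ has bounded nonnegative coefficients. For $x\in(0,\infty)^2$,
\[
(\wt A+\Lambda(1,x))^{-1}=C\bigl(I+(\Lambda(1,x)-I)C\bigr)^{-1}=C^{1/2}\bigl(L(1,x)+\pi^*\pi\bigr)^{-1}C^{1/2},
\]
and compression to $\sM$ gives
\begin{equation}\label{pi}
\pi\bigl(L(1,x)+\pi^*\pi\bigr)^{-1}\pi^*=(f(1,x)+I)^{-1}.
\end{equation}
As $L(1,1,1)+\pi^*\pi=I$, the operator $\pi\pi^*=(f(1,1,1)+I)^{-1}$ is invertible. Let $\cH=\ker\pi$. The operator
\[
J(\f\oplus g)=\pi^*(\pi\pi^*)^{-1}\f+g
\]
maps $\sM\oplus\cH$ bijectively onto $\sH$, and $\pi J=P_\sM$. For the pencil $A(z)=J^*L(z)J$ one has $A_{22}(1,1,1)=I_\cH$, so $A_{22}(z)$ is invertible on $\Omega_3$. Now \eqref{pi} reads
\[
P_\sM\bigl(A(1,x)+P_\sM\bigr)^{-1}\uphar\sM=(f(1,x)+I)^{-1}.
\]
By the block inversion formula, \eqref{long} holds at the points $(1,x)$. By homogeneity and analyticity it holds on $\Omega_3$.

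(2) Regard the function $f$ of Proposition \ref{constr} as a function of $n$ variables. Then $fI_\sM\in\cP_n(\sM)$. Suppose that $fI_\sM$ has the form \eqref{long}. For a unit vector $\f\in\sM$ put $V(x)=\f\oplus(-A_{22}(x)^{-1}A_{21}(x)\f)$. Then $A(x)V(x)=f(x)\f\oplus0$, and \eqref{homk} holds with $V_j=A_j^{1/2}V$. This is impossible by Lemma \ref{sos} and Proposition \ref{constr} (3).
\end{proof}

\begin{remark}
(i) By \cite{BK}, a rational matrix function in $\cB_n$ has a representation \eqref{long} with finite-dimensional $\cH$. Hence (1) also solves the problem in its rational form for three variables.

(ii) The substance of Theorem \ref{bess} is (1). Wronskians of hyperbolic polynomials which are not sums of squares were found earlier in \cite{KPV} and, in four variables, in \cite{Sa}; they provide obstructions of the same kind as in (2). The additional property of \eqref{example} is the decomposition \eqref{agler}, on which Theorems \ref{counter} (1) and \ref{mcc} (2) rest.

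(iii) The preprint \cite{Be2} asserts that the real rational parts of $\cB_n$ and $\cP_n$ coincide for all $n$. For $n\ge4$ this is contradicted by the real rational function \eqref{example}.
\end{remark}

\subsection{Local and global matrix monotonicity}
A scalar holomorphic function on $\dC_+^d$ with nonnegative imaginary part is called a Pick function. It is a \textit{Pick--Agler function} if its transform \eqref{cayM} is the transfer function of a unitary operator or, equivalently by Lemma \ref{cayley}, if it has a realization. By \cite{AMY,Pas}, the locally matrix monotone functions on an open set $E\subset\dR^d$ are the Pick--Agler functions which continue analytically across $E$ with real values. McCarthy's Champagne conjecture, as formulated in \cite{BPT}, states that for convex $E$ every such function is matrix monotone on $E$. For $d=1$ this is part of L\"owner's theorem.

\begin{theorem}\label{mcc}
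The Champagne conjecture is true for $d=2$ and false for every $d\ge3$. More precisely:
\begin{enumerate}
\item a Pick function of two variables which continues analytically, with real values, across an open star-shaped set $E\subset\dR^2$ is matrix monotone on $E$;
\item for $d\ge3$ there is a rational Pick--Agler function which is analytic and real on the convex set $(-\infty,0)^d$ and is not matrix monotone there.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Denote the function by $F$. Extended to $\dC_-^2$ by symmetry, it belongs to $\wt R_2(\dC)$, and $E\subset\reg F$. Let $X\le Y$ be commuting pairs in $E$. The segments joining their joint eigenvalues to a center of $E$ form a compact star-shaped set $E_0\subset E$. Choose $\mu\in\dR$ with $F+\mu>0$ on $E_0$, and let $\wt A$ be the realization of $F$ from Theorem \ref{exactN}. By \eqref{exact}, $\wt A-\Lambda(\mu,x)$ is invertible for all $x\in E_0$. Lemma \ref{star} and \eqref{real} give
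\[
-(F(X)+\mu I)^{-1}\le-(F(Y)+\mu I)^{-1}.
\]
Both $F(X)+\mu I$ and $F(Y)+\mu I$ are positive definite, and therefore $F(X)\le F(Y)$.

(2) This is contained in Theorem \ref{counter}.
\end{proof}

\appendix
\section{Transfer functions in several variables}\label{app}

Let
\[
T=\begin{bmatrix}T_{11}&T_{12}\\ T_{21}&T_{22}\end{bmatrix}
\]
be a unitary operator in the space $\sM\oplus\sK$ of \eqref{decomp}. The set
\[
\cO(T)=\{z\in\dC^d:\ I_\sK-T_{22}z_\sK\ \text{is invertible}\}
\]
is open and contains $\dD^d$. The \textit{transfer function}
\[
\Theta_T(z)=T_{11}+T_{12}z_\sK(I-T_{22}z_\sK)^{-1}T_{21}
\]
is holomorphic on $\cO(T)$. For $h\in\sM$ and $k=(I-T_{22}z_\sK)^{-1}T_{21}h$ one has $T(h\oplus z_\sK k)=\Theta_T(z)h\oplus k$, so that
\[
\|h\|^2-\|\Theta_T(z)h\|^2=\|k\|^2-\|z_\sK k\|^2.
\]
Moreover, $\Theta_T(z)^*=\Theta_{T^*}(\bar z)$. Hence $\Theta_T\in\bS_d(\sM)$, and $\Theta_T$ is unitary on $\cO(T)\cap\dT^d$.

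For $z\in\cO(T)$ the Schur complement of the lower right block of $I-T\Lambda(z_0,z)$ equals $I-z_0\Theta_T(z)$. These two operators are therefore invertible simultaneously, and then
\begin{equation}\label{SF}
P_\sM\bigl(I-T\Lambda(z_0,z)\bigr)^{-1}\uphar\sM=\bigl(I-z_0\Theta_T(z)\bigr)^{-1}.
\end{equation}

\begin{lemma}\label{block}
Let $(z_0,\tau)\in\dT^{1+d}$. Then $I-T\Lambda(z_0,\tau)$ is invertible if and only if $\tau\in\cO(T)$ and $I-z_0\Theta_T(\tau)$ is invertible.
\end{lemma}

\begin{proof}
It only remains to show that the invertibility of $N=I-T\Lambda(z_0,\tau)$ implies $\tau\in\cO(T)$. Since $I-N$ is unitary, $2\RE N=N^*N\ge\eps I$ for some $\eps>0$. The compression $I-T_{22}\tau_\sK$ of $N$ to $\sK$ then has a uniformly positive real part and is invertible.
\end{proof}

\end{document}
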